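# Monotone formulas have shrinkage exponent greater than 5/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the 2.51-th moment of the sensitivity of a monotone Boolean function is a lower bound on its monotone formula size. We deduce that the shrinkage exponent of monotone formulas is at least 2.51. The best previous bound was 2, which holds for all De Morgan formulas. We also deduce that monotone formulas for majority have size $\Omega(n^{2.51})$, whereas the best lower bound had been quadratic since 1971. The proofs are elementary and self-contained.

## 1. Introduction

A *monotone formula* is a binary tree of AND and OR gates whose leaves are variables or constants. Its size is the number of variable leaves. For a monotone function $f$, let $L(f)$ be the least size of a monotone formula computing $f$.

The random restriction $R_p$ independently leaves each variable free with probability $p$, and otherwise fixes it to a uniform bit. Call $\beta\ge1$ *admissible* if there is a constant $C$ such that
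$$\mathbb E\,L(f|R_p)\le C\,(1+p^\beta L(f))$$
for all monotone $f$ and all $p\in(0,1]$. The *monotone shrinkage exponent* $\Gamma$ is the supremum of the admissible numbers.

### Previous results

**Shrinkage.** De Morgan formulas have shrinkage exponent exactly 2 (Håstad [3], sharpened by Tal [13]). Read-once formulas have exponent $\log_{\sqrt5-1}2\approx3.27$ (Paterson–Zwick [10], Dubiner–Zwick [2], Håstad–Razborov–Yao [4]). For monotone formulas the known bounds were
$$2\le\Gamma\le\log_{\sqrt5-1}2.$$
The upper bound is conjectured to be the truth; see Rossman [12] on this longstanding question. To my knowledge, it was open whether $\Gamma>2$.

**Majority.** Let $T_k^n$ be the function that equals 1 when at least $k$ of its $n$ inputs are 1, and let $\mathrm{MAJ}_{2k-1}=T_k^{2k-1}$.

- Khrapchenko's method [7] gives $L(T_k^n)\ge k(n-k+1)$. Ueno [14] improved this additively for majority. Both bounds allow negations.
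- Radhakrishnan [11] proved $L(T_k^n)=\Omega(kn\log(n/k))$ for $2\le k\le n/2$.
- Valiant [15] proved $L(\mathrm{MAJ}_n)=O(n^{5.3})$.

All these lower bounds are quadratic for majority. Kozachinskiy and Podolskii [8] discuss the open problem of proving a superquadratic one.

**Amplification.** A monotone formula that distinguishes independent bits of bias $\frac12-\delta$ from bits of bias $\frac12+\delta$ has size $\Omega(\delta^{-2})$, by the Moore–Shannon bound [9]. Boppana [1] obtained the optimal exponent $\log_{\sqrt5-1}2$ for read-once formulas.

### New results

Let $D_f(x)$ be the set of coordinates whose flip changes $f(x)$. The *sensitivity* is $s_f(x)=|D_f(x)|$, and the *total influence* $I(f)$ is its mean under the uniform distribution.

Call a probability distribution $w$ on $\{0,1\}^n$ *$\lambda$-smooth* if $w(x')\ge\lambda w(x)$ whenever $x,x'$ differ in one coordinate. Throughout, $\gamma=2+\theta$, where $\theta\in[\frac12,1]$ and $\lambda\in(0,1)$ satisfy
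$$2+\theta\le 2\lambda^2\,\theta^{-\theta/(1+\theta)}.\tag{1}$$
Two valid choices are:

- $(\gamma,\lambda)=(5/2,\ 0.997)$, since $2^{1/3}>1.2599$;
- $(\gamma,\lambda)=(2.51,\ 0.9999)$, since $0.51^{-51/151}>1.2553$.

**Theorem 1.** For every monotone $f$ and every $\lambda$-smooth $w$,
$$L(f)\ \ge\ \mathbb E_{x\sim w}\,s_f(x)^\gamma .$$
In particular, $I(f)\le L(f)^{1/2.51}$.

**Theorem 2.** $L(\mathrm{MAJ}_{2k-1})\ge10^{-4}k^{2.51}$. More generally, $L(T_k^n)=\Omega(k^{1.51}n)$ uniformly for $1\le k\le(n+1)/2$.

**Theorem 3.** $\Gamma$ equals the supremum of the numbers $\alpha\ge1$ such that $I(f)=O(L(f)^{1/\alpha})$ for all monotone $f$.

**Theorem 4.** $\Gamma\ge2.51$. Moreover, for all monotone $f$ and all $p\in(0,1]$,
$$\mathbb E\,L(f|R_p)=O\big(p^{5/2}L(f)+p\,L(f)^{2/5}\big).$$

Thus monotone formulas shrink polynomially faster than general ones, and majority requires superquadratic monotone formulas. We also raise the amplification bound to $\Omega(\delta^{-2.51})$ for all monotone formulas (Section 4.1).

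We do not determine $\Gamma$ exactly. Theorem 3 reduces that problem to an inequality about total influence.

### A related method

Our argument has a parallel in Ueno's paper [14]. The sensitive edges of $f$ are the *singleton cells* of its communication matrix $f^{-1}(1)\times f^{-1}(0)$, and Khrapchenko's bound counts them. Ueno fixes all but three variables and observes that rectangles containing pairs of singleton cells in the resulting submatrix must intersect. He adds one clique constraint per submatrix to the linear programming bound of [6], and sums these local gains.

A similar intersection can occur at any gate. Consider a gate $g\vee h$ and a two-dimensional subcube on which $g=x_i$ and $h=x_j$. The rectangles $g^{-1}(1)\times g^{-1}(0)$ and $h^{-1}(1)\times h^{-1}(0)$ each contain a pair of singleton cells there. They therefore intersect, in the cell (top corner, bottom corner). Only two of the four singleton cells survive in $g\vee h$.

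We sum this loss over all such subcubes, using a direct charging argument in place of Ueno's linear program. Because the loss is collected at every gate, it improves the exponent.

## 2. Proof of Theorem 1

**Lemma 5.** For positive reals $A,B,t,u$ and $m=(A+B)/2$,
$$\lambda^2\left(\frac{t^\gamma+u^\gamma}{tu}+\frac{A^{\gamma-1}}u+\frac{B^{\gamma-1}}t\right)\ \ge\ \gamma(\gamma-1)\,m^\theta .$$

*Proof.* Put $R=\sqrt{(t^2+u^2)/2}$. Then $tu\le R^2$ and $t^\gamma+u^\gamma\ge2R^\gamma$. So the first term in the bracket is at least $2R^\theta$.

Let $P=A^{1+\theta}/u+B^{1+\theta}/t$ be the sum of the other two terms. Hölder's inequality, followed by the power mean inequality with $1/\theta\le2$, gives
$$(2m)^{1+\theta}\le P\,(t^{1/\theta}+u^{1/\theta})^\theta\le P\,2^\theta R .$$
Hence $P\ge2m^{1+\theta}/R$. With $r=R/m$, the bracket is therefore at least $2m^\theta(r^\theta+1/r)$.

The function $r^\theta+1/r$ is minimized at $r=\theta^{-1/(1+\theta)}$, where it equals $(1+\theta)\theta^{-\theta/(1+\theta)}$. Now apply (1). ∎

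Fix a $\lambda$-smooth $w$, and put $\Phi(f)=\sum_xw(x)s_f(x)^\gamma$.

**Proposition 6.** For all monotone $g,h$, we have $\Phi(g\vee h)\le\Phi(g)+\Phi(h)$.

*Proof.* Let $f=g\vee h$ and
$$\Delta(x)=s_g(x)^\gamma+s_h(x)^\gamma-s_f(x)^\gamma .$$
We must show that $\sum_xw(x)\Delta(x)\ge0$.

The *type* of a point $x$ is the pair $g(x)h(x)$. For a monotone function, every sensitive coordinate of a 0-input is 0, and every sensitive coordinate of a 1-input is 1. This gives the following table.

| type of $x$ | 00 | 10 | 01 | 11 |
|---|---|---|---|---|
| $D_f(x)$ | $D_g(x)\cup D_h(x)$ | $D_g(x)$ | $D_h(x)$ | $D_g(x)\cap D_h(x)$ |

For example, at a point of type 10, flipping a coordinate of $D_g(x)$ lowers $x$, so $h$ stays 0.

For $z$ of type 11, put
$$t(z)=|D_g(z)\setminus D_h(z)|,\qquad u(z)=|D_h(z)\setminus D_g(z)|.$$

**Squares.** A *square* is a triple $Q=(y,i,j)$ in which $y$ has type 00,
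$$i\in D_g(y)\setminus D_h(y),\qquad j\in D_h(y)\setminus D_g(y).$$
Then $i\ne j$ and $y_i=y_j=0$. The *corners* of $Q$ are $y$, $y+e_i$, $y+e_j$ and $z=y+e_i+e_j$. Their types are 00, 10, 01 and, by monotonicity, 11. It follows that
$$i\in D_g(z)\setminus D_h(z),\qquad j\in D_h(z)\setminus D_g(z).\tag{2}$$

For this square write $A=s_g(y)$, $B=s_h(y)$, $m=(A+B)/2$, $t=t(z)$ and $u=u(z)$. All five numbers are positive. Define a charge at each corner:
$$\begin{aligned}
\kappa(Q,y)&=-\gamma(\gamma-1)m^\theta, &\kappa(Q,y+e_i)&=B^{\gamma-1}/t,\\
\kappa(Q,z)&=(t^\gamma+u^\gamma)/(tu), &\kappa(Q,y+e_j)&=A^{\gamma-1}/u.
\end{aligned}$$
We claim that for every point $x$,
$$\Delta(x)\ \ge\sum_{Q:\ x\text{ is a corner of }Q}\kappa(Q,x).\tag{3}$$

**Type 00.** Let $a,b,c$ be the sizes of $D_g(x)\setminus D_h(x)$, $D_h(x)\setminus D_g(x)$ and $D_g(x)\cap D_h(x)$. Exactly $ab$ squares have $x$ as a corner, and each has $m=c+(a+b)/2$. Since $v\mapsto v^\theta$ is concave, Jensen's inequality gives
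$$\begin{aligned}
-\Delta(x)&\le(a+b+c)^\gamma-(a+c)^\gamma-(b+c)^\gamma+c^\gamma\\
&=\gamma(\gamma-1)\int_0^a\!\!\int_0^b(c+\xi+\eta)^\theta\,d\eta\,d\xi\\
&\le ab\,\gamma(\gamma-1)\Big(c+\frac{a+b}2\Big)^\theta .
\end{aligned}$$
This is (3), including when $ab=0$.

**Type 11.** Let $t=t(x)$, $u=u(x)$ and $d=|D_g(x)\cap D_h(x)|$. Then
$$\Delta(x)=(t+d)^\gamma+(u+d)^\gamma-d^\gamma\ge t^\gamma+u^\gamma .$$
A square with corner $x$ is determined by $(i,j)$, so by (2) there are at most $tu$ such squares. Each has charge $(t^\gamma+u^\gamma)/(tu)$ at $x$. This proves (3).

**Type 10.** Here $\Delta(x)=s_h(x)^\gamma$. Consider a square $(y,i,j)$ with $x=y+e_i$.

If $k\in D_h(y)$, then $k\ne i$, $x_k=0$, and
$$h(x+e_k)\ge h(y+e_k)=1.$$
As $h(x)=0$, this shows that $D_h(y)\subseteq D_h(x)$. Consequently $B\le s_h(x)$ and $j\in D_h(x)$.

Now fix $j\in D_h(x)$. This fixes $z=x+e_j$, and by (2) it leaves at most $t(z)$ choices of $i$. Each resulting square has charge at most $s_h(x)^{\gamma-1}/t(z)$ at $x$. So the squares with this $j$ contribute at most $s_h(x)^{\gamma-1}$ in total. Summing over the $s_h(x)$ choices of $j$ proves (3).

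**Type 01.** Exchange the roles of $g$ and $h$.

Finally, multiply (3) by $w(x)$ and sum over $x$. The three upper corners of a square have positive charge and weight at least $\lambda^2w(y)$. Therefore
$$\sum_xw(x)\Delta(x)\ge\sum_{Q=(y,i,j)}w(y)\left[\lambda^2\Big(\frac{t^\gamma+u^\gamma}{tu}+\frac{A^{\gamma-1}}u+\frac{B^{\gamma-1}}t\Big)-\gamma(\gamma-1)m^\theta\right].$$
Every summand is nonnegative by Lemma 5. ∎

*Proof of Theorem 1.* Write $\bar x$ for the bitwise complement of $x$, and let $g^*(x)=1-g(\bar x)$. Then $g^*$ is monotone, $s_{g^*}(x)=s_g(\bar x)$, and $(g\wedge h)^*=g^*\vee h^*$. Applying Proposition 6 to $g^*,h^*$ and the $\lambda$-smooth distribution $x\mapsto w(\bar x)$ gives
$$\Phi(g\wedge h)\le\Phi(g)+\Phi(h).$$
A variable has $\Phi=1$ and a constant has $\Phi=0$. Induction on the formula gives $\Phi(f)\le L(f)$.

For uniform $w$, Jensen's inequality gives $I(f)^\gamma\le\Phi(f)$. ∎

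As an example, take $\mathrm{MAJ}_3$ with uniform $w$. Theorem 1 gives $L\ge\frac68\cdot2^{5/2}>4$, hence $L\ge5$. This is the monotone case of Ueno's basic example.

Monotonicity is essential in Theorem 1. Parity has sensitivity $n$ everywhere, yet it has De Morgan formulas of size $O(n^2)$.

## 3. Proof of Theorem 2

Let $n=2k-1$. Let $d(x)$ be the distance from the Hamming weight of $x$ to the set $\{k-1,k\}$. Put $w(x)=\lambda^{d(x)}/Z$, where $Z$ is the normalizing constant. This distribution is $\lambda$-smooth. No layer of the cube has more than $\binom nk$ points, so
$$Z\le\frac{2\binom nk}{1-\lambda}.$$
The two middle layers contain $2\binom nk$ points, and majority has sensitivity $k$ at each of them. Theorem 1 gives
$$L(\mathrm{MAJ}_{2k-1})\ge(1-\lambda)k^\gamma .$$
Take $(\gamma,\lambda)=(2.51,\ 0.9999)$.

For $n\ge2k-1$, take an optimal formula for $T_k^n$. Keep its $2k-1$ least frequent variables and set the others to 0. The result computes $\mathrm{MAJ}_{2k-1}$ and has size at most $\frac{2k-1}nL(T_k^n)$. Hence $L(T_k^n)\ge\frac12\cdot10^{-4}k^{1.51}n$. ∎

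In particular, monotone circuits of fan-in two for majority have depth at least $2.51\log_2n-O(1)$.

## 4. From influence to shrinkage

We cut a formula into pieces that shrink to bounded expected size. An influence bound shows that most pieces in fact become constant. A second-moment bound shows that the remaining pieces contribute little. This improves the shrinkage exponent, and the improvement can be iterated.

The cutting step adapts decompositions of Impagliazzo, Meka and Zuckerman [5] and Tal [13]. The separate treatment of frequent variables is also an idea from [5].

For a formula $G$, we write $L(G|\rho)$ for the complexity of the function computed by $G$ under the restriction $\rho$. We use the fact that $R_q$ followed by an independent $R_{q'}$ is distributed as $R_{qq'}$.

### 4.1 The probability of staying nonconstant

Let $\mu_r(f)$ be the probability that $f=1$ when the input bits are independently 1 with probability $r$.

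**Lemma 7.** Suppose $I(f)\le K\,L(f)^{1/\alpha}$ for all monotone $f$. Then for all monotone $f$ and $p\le\frac12$,
$$\Pr[f|R_p\text{ is nonconstant}]=\mu_{(1+p)/2}(f)-\mu_{(1-p)/2}(f)\le2Kp\,L(f)^{1/\alpha}.$$

*Proof.* A monotone function is nonconstant exactly when it is 1 at the all-ones input and 0 at the all-zeros input. Setting all free variables of $R_p$ to 1 gives independent bits of bias $(1+p)/2$. Setting them all to 0 gives bias $(1-p)/2$. This proves the equality.

Let $I_r(f)$ be the expected sensitivity at bias $r$. Differentiating the multilinear extension of $f$ gives the Margulis–Russo formula $\frac d{dr}\mu_r(f)=I_r(f)$.

For $r\in[\frac12,\frac34]$, let $\sigma$ independently fix each variable to 1 with probability $2r-1$ and leave it free otherwise. Filling in the free variables uniformly gives bias $r$. Whether $i\in D_f(x)$ does not depend on $x_i$. Therefore
$$(2-2r)\,I_r(f)=\mathbb E\,I(f|\sigma)\le K\,L(f)^{1/\alpha},$$
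and so $I_r(f)\le2K\,L(f)^{1/\alpha}$. For $r\in[\frac14,\frac12]$ the same bound follows by fixing variables to 0. Now integrate over $r\in[\frac{1-p}2,\frac{1+p}2]$. ∎

By Theorem 1 we may take $K=1$ and $\alpha=2.51$. So if $0<\delta\le\frac14$ and $\mu_{1/2+\delta}(f)-\mu_{1/2-\delta}(f)\ge\frac13$, then $L(f)\ge(12\delta)^{-2.51}$. This is the amplification bound stated in the introduction.

### 4.2 Cutting a formula

**Lemma 8.** Let $F$ be a monotone formula of size at most $S$, and let $\ell\ge2$ be real. There are monotone formulas $G_1,\dots,G_N$, each of size at most $\ell$, with $N\le1+16S/\ell$, such that:

1. $L(F|\rho)\le\sum_jL(G_j|\rho)$ for every restriction $\rho$;
2. a variable that occurs $k$ times in $F$ occurs in at most $2k$ of the $G_j$.

*Proof.* If $F$ has size at most $\ell$, take $G_1=F$. Otherwise call a node *large* if its subformula has size greater than $\ell/2$, and *small* otherwise. The root is large and all leaves are small.

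Call a large node *special* if it has zero or two large children. Large nodes with no large child have disjoint subformulas, so there are at most $2S/\ell$ of them. Hence there are at most $4S/\ell$ special nodes.

Every other large node has one large and one small child. These nodes form at most $4S/\ell$ maximal paths, since each path ends directly above a different special node.

Cut each path into consecutive segments, closing a segment as soon as its small children have total size greater than $\ell/2$. This total is then at most $\ell$. At most one segment per path has total at most $\ell/2$. So there are at most $2S/\ell+4S/\ell=6S/\ell$ segments.

A segment, together with its small children, computes a monotone function of the variables and of the value $v$ of the large child of its lowest node. This function equals
$$G^0\vee(G^1\wedge v),$$
where $G^b$ is obtained by substituting $b$ for $v$. Both $G^0$ and $G^1$ have size at most $\ell$.

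Take as pieces the formulas $G^0,G^1$ of every segment, and the two child subformulas of every large node with no large child. There are at most $12S/\ell+4S/\ell$ pieces.

Rewriting all segments as above expresses $F$ as a monotone formula in which each piece is used once. This proves (1) of the lemma. Each leaf of $F$ lies in at most two pieces, which proves (2) of the lemma. ∎

### 4.3 A second-moment bound

Write $\|X\|_2=(\mathbb EX^2)^{1/2}$.

**Lemma 9.** If $\beta$ is admissible and $\delta>0$, then for all monotone $f$ and all $p\in(0,1]$,
$$\|L(f|R_p)\|_2=O\big(p^{-\delta}(1+p^\beta L(f))\big).$$
The implied constant depends only on $\beta$ and $\delta$.

*Proof.* Let $C$ be an admissibility constant for $\beta$. Let $M(p)$ be the least number $M\ge1$ such that
$$\|L(f|R_p)\|_2\le M(1+p^\beta L(f))$$
for all monotone $f$. Restriction never increases size, so $M(p)\le p^{-\beta}$.

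For $p\le\frac18$, put
$$\ell=p^{-1/3}\ge2,\qquad q=\ell^{-1/\beta},\qquad p'=p/q=p^{1-1/(3\beta)}.$$
We will show that
$$M(p)\le C_0\,M(p')\tag{4}$$
for a constant $C_0$ independent of $p$.

This suffices. Each application of (4) multiplies $\log(1/p)$ by $1-1/(3\beta)$. After $O(\log\log(1/p))$ applications the parameter exceeds $\frac18$, where $M\le8^\beta$. So $M(p)$ is polylogarithmic in $1/p$, and hence is $O(p^{-\delta})$.

To prove (4), let $F$ be an optimal formula for a nonconstant $f$, and let $S=L(f)$. Call a variable *heavy* if it occurs more than $pS$ times in $F$. There are at most $1/p$ heavy variables.

**Step 1: the heavy variables are fixed.** Let $G$ be obtained from $F$ by fixing all heavy variables in any way. Cut $G$ by Lemma 8 with parameter $\ell$. For a single restriction $\rho\sim R_q$, put $X_j=L(G_j|\rho)$ and $X=\sum_jX_j$. Then
$$0\le X_j\le\ell,\qquad \mathbb EX_j\le C(1+q^\beta\ell)=2C.$$

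Each piece has at most $\ell$ variables, and each of these occurs in at most $2pS$ pieces. So $G_j$ shares a variable with at most $2p\ell S$ pieces, itself included. Their total contribution to $X$ is at most $2p\ell^2S=2S/\ell$. Every other $X_k$ is independent of $X_j$. Hence
$$\mathbb E[X_jX]\le\mathbb EX_j\,(\mathbb EX+2S/\ell).$$
Summing over $j$ and using $1/\ell=q^\beta$, we obtain
$$\|L(G|R_q)\|_2\le\|X\|_2\le\mathbb EX+2S/\ell\le C_1(1+q^\beta S),\qquad C_1=32C+2.$$

Now apply an independent $R_{p'}$. The definition of $M(p')$, used conditionally on the first restriction, gives
$$\|L(G|R_p)\|_2\le M(p')\big(1+(p')^\beta C_1(1+q^\beta S)\big)\le Y,$$
where
$$Y=(1+C_1)\,M(p')\,(1+p^\beta S)\ge1.$$

**Step 2: the heavy variables are restored.** Let $\rho\sim R_p$, and condition on its action on the heavy variables. Let $J$ be the set of heavy variables it leaves free.

For $T\subseteq J$, obtain $F_T$ from $F$ by setting $T$ to 1, setting $J\setminus T$ to 0, and fixing the other heavy variables as $\rho$ does. By monotonicity,
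$$f|\rho=\bigvee_{T\subseteq J}\Big((F_T|\rho)\wedge\bigwedge_{i\in T}x_i\Big).$$
Step 1 applies to every $F_T$. By the triangle inequality, the conditional 2-norm of $L(f|\rho)$ is at most
$$2^{|J|}(Y+|J|)\le4^{|J|}Y.$$
There are at most $1/p$ heavy variables, each free independently with probability $p$. So $\mathbb E\,16^{|J|}\le(1+15p)^{1/p}\le e^{15}$.

It follows that $\|L(f|R_p)\|_2\le e^{15/2}Y$, which proves (4). ∎

### 4.4 Proof of Theorem 3

**An influence bound implies shrinkage.** Suppose that $\alpha>1$ and $I(f)=O(L(f)^{1/\alpha})$ for all monotone $f$. The number 1 is admissible, because each leaf stays free with probability $p$.

Let $\beta<\alpha$ be admissible, and put $\delta=(1-\beta/\alpha)/4$. We show that $\beta+\delta$ is admissible. The range $p>\frac12$ is trivial, so assume $p\le\frac12$.

Cut an optimal formula for $f$ by Lemma 8 with $\ell=p^{-\beta}\ge2$. For each piece $G_j$, Lemmas 7 and 9 give
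$$\Pr[G_j|R_p\text{ is nonconstant}]=O(p^{1-\beta/\alpha})=O(p^{4\delta}),\qquad\|L(G_j|R_p)\|_2=O(p^{-\delta}).$$
Constants have size 0, so Cauchy–Schwarz gives
$$\mathbb E\,L(G_j|R_p)=O(p^{2\delta}p^{-\delta})=O(p^\delta).$$
Summing over the pieces,
$$\mathbb E\,L(f|R_p)\le(1+16p^\beta L(f))\cdot O(p^\delta)=O(1+p^{\beta+\delta}L(f)).$$

Thus $\beta+\delta$ is admissible. This step multiplies $\alpha-\beta$ by $1-1/(4\alpha)$. Iterating from $\beta=1$ gives admissible numbers converging to $\alpha$, so $\Gamma\ge\alpha$.

**Shrinkage implies an influence bound.** Let $\beta$ be admissible with constant $C$. Every sensitive variable of a function $g$ must occur in every formula for $g$, so $I(g)\le L(g)$. For nonconstant $f$, take $p=L(f)^{-1/\beta}$. Then
$$p\,I(f)=\mathbb E\,I(f|R_p)\le\mathbb E\,L(f|R_p)\le2C.$$
Hence $I(f)\le2C\,L(f)^{1/\beta}$. ∎

### 4.5 Proof of Theorem 4

Theorems 1 and 3 give $\Gamma\ge2.51$. Any number between 1 and an admissible number is admissible, so $5/2$ is admissible.

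Let $f$ be nonconstant and put $p_0=L(f)^{-2/5}$. If $p\ge p_0$, then $p^{5/2}L(f)\ge1$, and admissibility gives $\mathbb E\,L(f|R_p)=O(p^{5/2}L(f))$.

If $p<p_0$, first apply $R_{p_0}$, which leaves expected size $O(1)$. Then apply $R_{p/p_0}$, which keeps each remaining leaf free with probability $p/p_0$. The final expected size is $O(p/p_0)=O(p\,L(f)^{2/5})$. ∎

## References

1. R. Boppana. Amplification of probabilistic Boolean formulas. FOCS 1985.
2. M. Dubiner and U. Zwick. How do read-once formulae shrink? *Combin. Probab. Comput.* 3 (1994).
3. J. Håstad. The shrinkage exponent of De Morgan formulas is 2. *SIAM J. Comput.* 27 (1998).
4. J. Håstad, A. Razborov and A. Yao. On the shrinkage exponent for read-once formulae. *Theoret. Comput. Sci.* 141 (1995).
5. R. Impagliazzo, R. Meka and D. Zuckerman. Pseudorandomness from shrinkage. FOCS 2012.
6. M. Karchmer, E. Kushilevitz and N. Nisan. Fractional covers and communication complexity. *SIAM J. Discrete Math.* 8 (1995).
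7. V. M. Khrapchenko. A method of obtaining lower bounds for the complexity of π-schemes. *Math. Notes* 10 (1971).
8. A. Kozachinskiy and V. Podolskii. Multiparty Karchmer–Wigderson games and threshold circuits. CCC 2020; arXiv:2002.07444.
9. E. Moore and C. Shannon. Reliable circuits using less reliable relays. *J. Franklin Inst.* 262 (1956).
10. M. Paterson and U. Zwick. Shrinkage of De Morgan formulae under restriction. *Random Structures Algorithms* 4 (1993).
11. J. Radhakrishnan. Better lower bounds for monotone threshold formulas. *J. Comput. System Sci.* 54 (1997).
12. B. Rossman. Shrinkage of decision lists and DNF formulas. arXiv:2012.05132 (2020).
13. A. Tal. Shrinkage of De Morgan formulae by spectral techniques. FOCS 2014.
14. K. Ueno. A stronger LP bound for formula size lower bounds via clique constraints. STACS 2009; arXiv:0902.2146.
15. L. Valiant. Short monotone formulae for the majority function. *J. Algorithms* 5 (1984).
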